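# Conservative dynamics near the identity: exact universality, total renormalization, and an obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the conservative Ruelle–Takens problem in class $C^\infty$. In every dimension $d\ge2$, every volume-preserving or symplectic diffeomorphism of the ball is exactly the return map, on a periodic ball, of a diffeomorphism of the same kind arbitrarily $C^\infty$-close to the identity. In the volume-preserving case the orbit of the ball can fill all but an arbitrarily small part of the manifold. On tori we obtain total renormalizations, which involve every orbit. On the sphere, disc and annulus there is an obstruction: every area-preserving map near the identity either has KAM circles or is rigid. In particular, none is mixing.

## 1. Introduction

All maps are $C^\infty$ unless stated otherwise. We call $F$ *conservative* if $F^*\omega=\omega$, where $\omega$ is a volume form (case **V**) or a symplectic form (case **S**), in dimension $d\ge2$. The closed unit ball of $\mathbb R^d$ is $\mathbb B$.

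Which dynamics can be obtained by iterating a map close to the identity and rescaling? The question goes back to Ruelle, Takens and Newhouse [RT, NRT]. The best previous answers are as follows.

* A *dense set* of dynamics is realized by $C^r$-small perturbations of the identity, for every $r$. This is due to Turaev [T1, T2], and to Gonchenko, Shilnikov and Turaev [GST] for area-preserving maps.
* Berger and Turaev [BT1] realized certain area-preserving maps of positive metric entropy, proving Herman's conjecture. They point out that exact realization of all area-preserving maps is unknown.
* Fayad and Saprykina [FS] realized every volume-preserving map of $\mathbb B$ exactly, by a perturbation that is small in $C^{d+\varepsilon}$, where $\varepsilon<(d+1)^{-4}$.
* Berger, Gourmelon and Helfter [BGH] obtained exact realization in every $C^r$, $r\le\infty$, by *non-conservative* perturbations. They state the conservative and symplectic cases as an open problem.

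Our first theorem solves this problem for smooth maps.

**Theorem A.** *Let $(M,\omega)$ be a connected $d$-manifold, in case V or S, and let $f:\mathbb B\to\mathbb R^d$ be a conservative embedding. There are conservative diffeomorphisms $F$ of $M$, supported in a fixed compact subset of the interior and arbitrarily $C^\infty$-close to the identity, such that*
$$F^N\circ\psi=\psi\circ f\quad\text{on }\mathbb B .$$
*Here $\psi$ embeds a ball containing $\mathbb B\cup f(\mathbb B)$ into $M$ and multiplies $\omega$ by a constant, and the sets $F^i\psi(\mathbb B)$, $0\le i<N$, are disjoint. Moreover:*

1. *if $M$ is a domain in $\mathbb R^d$, then $\psi$ can be taken to be a homothety;*
2. *in case S, $F$ is Hamiltonian;*
3. *in case V, if $M$ has finite volume and $\varepsilon>0$ is given, these $N$ sets can be made to fill a proportion $1-\varepsilon$ of $M$.*

Following [BGH], a diffeomorphism $G$ of a manifold $V$ is a *total renormalization* of $g\in\mathrm{Diff}(V)$ if the following holds. There is a submanifold with corners $\Delta\subsetneq V$, met by every orbit of $g$ with bounded return times, and a bijective local diffeomorphism $\Delta\to V$ conjugating the first return map to $G$.

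It is proved in [BGH] that on $V=\mathbb T\times M'$, with $M'$ compact of positive dimension, every diffeomorphism compactly isotopic to the identity is a total renormalization of maps arbitrarily close to the identity. The authors ask whether this holds in the area-preserving or symplectic category. The next two theorems show that the answer depends on $V$.

**Theorem B.** *Every volume-preserving diffeomorphism $G$ of $\mathbb T^d$, $d\geq 2$, isotopic to the identity is a total renormalization of volume-preserving diffeomorphisms arbitrarily $C^\infty$-close to the identity. The domain is a box $[0,\frac1n)\times[0,\frac1q)\times\mathbb T^{d-2}$, with $n,q$ real, and the rescaling is $(x,y,z)\mapsto(nx,qy,z)$.*

Let $\Sigma$ be the round sphere, the closed disc or the annulus $\mathbb T\times[0,1]$. We say that a diffeomorphism $g$ of $\Sigma$ *has KAM circles* if, for some $j\ge1$, a set of positive area is a disjoint union of $C^1$ circles, each invariant under $g^j$ together with its two sides, and each with irrational rotation number. Such a map has no dense orbit, because $j$ of the circles cut $\Sigma$ into $j+1$ open $g^j$-invariant sets.

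**Theorem C.** *There are $r$ and $\delta_0>0$ such that every area-preserving diffeomorphism $g$ of $\Sigma$ with $\|g-\mathrm{id}\|_{C^r}\le\delta_0$ either has KAM circles or is rigid, meaning that $g^{n_i}\to\mathrm{id}$ in $C^1$ for some $n_i\to\infty$. In particular $g$ is not topologically mixing, and if it has positive topological entropy it is not transitive.*

By compactness of the rotation group, a bounded power of any rotation is close to the identity. So the same dichotomy holds in a $C^r$-neighbourhood of that group.

Rigidity was known for classes of pseudo-rotations [Br, AFLXZ], and Avila and Krikorian have announced almost reducibility for pseudo-rotations near rotations (see [FK]). Theorem C assumes nothing about periodic points, entropy or arithmetic.

**Corollary D.** *The area-preserving version of the $C^\infty$ total renormalization theorem of [BGH] is true on the torus and false on the annulus.*

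These are the only compact connected surfaces of the form $\mathbb T\times M'$.

**Corollary E.** *On every compact connected oriented surface, and for every $\varepsilon>0$, there are area-preserving maps arbitrarily $C^\infty$-close to the identity having an ergodic component with nonzero Lyapunov exponents and relative area at least $1-\varepsilon$. One can take $\varepsilon=0$ on $\mathbb T^2$, but not on the sphere, the disc or the annulus.*

This strengthens the solution of Herman's conjecture in [BT1], where the area of the chaotic set is only shown to be positive. The ergodic examples on $\mathbb T^2$ in [BGH] preserve an area form that depends on the example.

We do not treat finitely differentiable targets, the real-analytic category, or symplectic total renormalization for $d>2$.

**Method.** Strongly anisotropic rescaling makes a shear cheap to realize; this idea comes from [GST, T2, BT1]. We show that a product of $k$ shears can be realized conservatively on a ball whose size is only *polynomially* small in $k$. We also show that products of $k$ shears approximate a smooth map *faster than any power* of $k$. The remaining error can then be inserted directly. For Theorem B we concatenate perturbations as in [BGH], but renormalize twice, in transverse directions. Theorem C is proved by an induction that combines averaging, the twist theorem and Dirichlet's principle.

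## 2. Tools

On $\mathbb R^d$ we take $\omega=dw_1\wedge\dots\wedge dw_d$ in case V. In case S we take $\omega=\sum_{i\le d/2}dw_i\wedge dw_{i^*}$, where $i^*=i+d/2$. A *potential* is a form $\alpha$ of degree $\deg\omega-2$. It defines a conservative vector field by $i_{X_\alpha}\omega=d\alpha$. The time-one map of a family $\alpha_t$ means that of $X_{\alpha_t}$. "Periodic" means $\mathbb Z^d$-periodic, and $\|\cdot\|_s$ is the $C^s$ norm.

We use the standard interpolation, smoothing and composition estimates [Hö, Appendix A], in particular
$$\|u\circ h\|_s\le c_s\big(\|u\|_s(1+\|Dh\|_0)^s+\|u\|_1\|Dh\|_{s-1}\big).\tag{1}$$
Let $g_i=\mathrm{id}+u_i$. If $\sum\|u_i\|_1$ is bounded, then (1) and the discrete Gronwall inequality give
$$\|g_j\circ\dots\circ g_1-\mathrm{id}\|_s\le c_s\sum\|u_i\|_s.\tag{2}$$
If $\sum\|u_i\|_{s+1}$ is bounded, the mean value theorem then gives
$$\Big\|g_j\circ\dots\circ g_1-\mathrm{id}-\sum u_i\Big\|_s\le c_s\Big(\sum\|u_i\|_{s+1}\Big)^2.\tag{3}$$

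Let $\mathcal G$ be the set of conservative diffeomorphisms $\mathrm{id}+u$ of $\mathbb R^d$ with $u$ periodic and of mean zero. It is a group, because mean displacement is additive under composition.

**Lemma 1.** *There is $\nu=\nu(d)$ such that every $g\in\mathcal G$ with $\|g-\mathrm{id}\|_\nu$ small is the time-one map of periodic potentials $\alpha_t$ satisfying $\|\alpha_t\|_s\le c_s\|g-\mathrm{id}\|_{s+\nu}$ for all $s$.*

*Proof.* Put $g_t=\mathrm{id}+t(g-\mathrm{id})$. The form $g_t^*\omega-\omega$ is exact on $\mathbb T^d$ and vanishes for $t=0,1$. Apply Moser's method [Mo] to the segment from $\omega$ to $g_t^*\omega$, using the Hodge primitive. This gives diffeomorphisms $m_t$, smooth in $t$, with $m_t^*g_t^*\omega=\omega$ and $m_0=m_1=\mathrm{id}$.

Subtract from $g_t\circ m_t$ its mean displacement. The result is a path in $\mathcal G$ from $\mathrm{id}$ to $g$. Its generator $X_t$ has mean zero, so $i_{X_t}\omega$ is exact. Let $\alpha_t$ be its Hodge primitive. Each operation used satisfies a tame estimate with a fixed loss of derivatives. ∎

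### Fast approximation by shears

A set $I\subset\{1,\dots,d\}$ is *admissible* if it is a singleton (case V), or contains exactly one index of each pair $\{i,i^*\}$ (case S). A *shear field of type $I$* is a field $Y=X_\alpha$, where $\alpha$ is a periodic form in the variables $w_i$, $i\notin I$. It points in the directions $I$, does not depend on the variables in $I$, and has mean zero. Its flow is therefore $\mathrm{id}+tY\in\mathcal G$. We call $\mathrm{id}+Y$ a *shear*.

In Sections 2–4, $k$ is a large integer and $c$ denotes constants independent of $k$. We write $O(\epsilon)$ for a family bounded by $c_s\epsilon$ in $C^s$ for every $s$.

**Proposition 2.** *Let $f$ be the time-one map of a smooth family of periodic potentials, and fix $m$. For all large $k$,*
$$f=R\circ S_k\circ\dots\circ S_1,$$
*where the $S_j=\mathrm{id}+O(1)$ are shears, $R=\mathrm{id}+O(k^{-m})\in\mathcal G$, and $\|S_j\circ\dots\circ S_1-\mathrm{id}\|_0\le c$ for all $j$. In case V, each $S_j-\mathrm{id}$ either is independent of $w_2$ or depends only on $w_2$.*

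Density statements of this kind are known [T1, BT2]; we need the rate. The repeated correction by commutators below resembles the Solovay–Kitaev algorithm.

*Proof.* **Fourier modes.** Put $\mathbf e_\xi=e^{2\pi\mathrm i\,\xi\cdot w}$. We claim that a conservative mode $v\,\mathbf e_\xi$, $\xi\ne0$, is a sum of at most $d$ terms $\kappa Y$ or $\kappa[Y,Y']$. Here $|\kappa|\le c|v|$, and $Y,Y'$ are complex shear fields of $C^s$ norm at most $c_s|\xi|^{s+1}$.

In case V, choose $j$ with $\xi_j\neq0$, taking $j=2$ if possible. If $\xi=\xi_je_j$, then $v_j=0$ and the mode is a sum of shear fields. Otherwise put $\xi'=\xi-\xi_je_j$. Since $v\cdot\xi=0$, we have $v=\sum_{i\ne j}(v_i/\xi_j)(\xi_je_i-\xi_ie_j)$, and
$$[\mathbf e_{\xi'}\partial_j,\ \mathbf e_{\xi_je_j}\partial_i]=2\pi\mathrm i\,\mathbf e_\xi\,(\xi_j\partial_i-\xi_i\partial_j).$$
These fields have the stated dependence on $w_2$.

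In case S, the mode is a multiple of $X_{\mathbf e_\xi}$. If all the products $\xi_i\xi_{i^*}$ vanish, this is a shear field. Otherwise write $\xi=\xi_I+\xi_{I^c}$ with $I$ admissible. Then
$$\{\mathbf e_{\xi_I},\mathbf e_{\xi_{I^c}}\}=4\pi^2\Big(\sum_i\pm\,\xi_i\xi_{i^*}\Big)\mathbf e_\xi .$$
The signs can be prescribed by the choice of $I$, so the sum can be made a nonzero integer. This proves the claim.

**One correction.** Let $p=\lfloor k^{1/(d+2)}\rfloor$. Suppose $g=\mathrm{id}+O(\epsilon)\in\mathcal G$, where $\epsilon$ is a fixed negative power of $p$. By Lemma 1, $g=\mathrm{id}+X+O(\epsilon^2)$, with $X$ conservative and of mean zero. Its Fourier coefficients are at most $c_s\epsilon|\xi|^{-s}$ for every $s$. Thus the modes with $|\xi|>p$ contribute $O(\epsilon^2)$.

Decompose the other modes by the claim and take real parts. We get at most $cp^d$ terms with real shear fields and $\kappa\ge0$. To a term $\kappa Y$ associate the shear $\mathrm{id}+\kappa Y$. To a term $\kappa[Y,Y']$ associate the suitably ordered commutator of $\mathrm{id}+\sqrt\kappa\,Y$ and $\mathrm{id}+\sqrt\kappa\,Y'$. By Taylor's formula, this commutator differs from $\mathrm{id}+\kappa[Y,Y']$ in $C^s$ by at most $\kappa^{3/2}$ times a polynomial in $|\xi|$.

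Let $W$ be the product of all these maps. By (3) and the rapid decay of $\kappa$,
$$g\circ W^{-1}=\mathrm{id}+O(\epsilon^{3/2}).$$
The $C^s$ norms of the displacements of the individual shears have sum at most $c_s\sqrt\epsilon$.

**Conclusion.** Cut the isotopy into $p$ equal pieces, so that $f=f_p\circ\dots\circ f_1$ with $f_i=\mathrm{id}+O(1/p)$. Apply the correction a bounded number of times to each piece. This gives $f_i=R_i\circ W_i$, where $R_i=\mathrm{id}+O(k^{-m-1})$ and $W_i=\mathrm{id}+O(1/p)$ is a product of at most $cp^d$ shears.

By (2), the products $W_p\circ\dots\circ W_i$ and their inverses are $\mathrm{id}+O(1)$. The map $R=f\circ(W_p\circ\dots\circ W_1)^{-1}$ is a product of conjugates of the $R_i$ by these maps, so $R=\mathrm{id}+O(k^{-m})$. Each complete block $W_i$ moves points by at most $c/p$, and each incomplete block by at most $c/\sqrt p$. This bounds the partial products. We have used at most $cp^{d+1}\le k$ shears, and we pad the list with identities. ∎

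### Inserting a map into a translation

Let $x$ be one of the coordinates. A *window* of length $\ell\le1$ is a slab $\{x_0\le x\le x_0+\ell\}$. Let $\tau$ be the translation by $h\in(0,\ell/100]$ in the direction $x$, and let $S$ commute with $\tau$. A conservative diffeomorphism $P$ *inserts $S$* in the window if:

* $P=\tau$ outside the middle half of the window;
* $P$ increases $x$ by an amount between $h/2$ and $2h$;
* $P^i(w)=\tau^iS(w)$ whenever $w$ lies before the middle half and $P^i(w)$ lies after it.

**Lemma 3.** *Let $r\geq1$, and let $S$ be the time-one map of $\tau$-invariant potentials $\alpha_t$. If $\beta=\ell^{-r-3}\sup_t\|\alpha_t\|_{r+2}$ is small, then $S$ can be inserted by a map $P$ with $\|P-\tau\|_r\le c_r\beta$.*

*Proof.* Let $\chi(x)$ be a rescaled fixed step function, equal to $0$ for $x\le x_0+0.4\ell$ and to $1$ for $x\ge x_0+0.6\ell$. Let $\Gamma$ be the time-one map of $\chi\alpha_t$. Then $\|\Gamma-\mathrm{id}\|_{r+1}\le c_r\ell\beta$. Also $\Gamma=\mathrm{id}$ for $x\le x_0+0.4\ell$, and $\Gamma=S$ for $x\ge x_0+0.65\ell$. Take $P=\Gamma\tau\Gamma^{-1}$. All the properties follow from $S\tau=\tau S$ and $P^i=\Gamma\tau^i\Gamma^{-1}$. ∎

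The construction respects periodicity, or compact support, in the other variables.

## 3. Proof of Theorem A

Fix $r\ge1$ and $\varepsilon\in(0,\frac14)$. We construct maps $F=F_k$ tending to the identity in $C^r$.

### Step 1. Reductions

The embeddings $w\mapsto (f(tw)-f(0))/t+tf(0)$ join $Df(0)$ to $f$, and the groups $SL_d(\mathbb R)$ and $Sp_d(\mathbb R)$ are connected. So $f$ is joined to the inclusion by a smooth path of conservative embeddings. The generator has a potential on the moving ball. Extending this potential, we extend $f$ to the time-one map of compactly supported potentials.

Conjugate by a homothety so that these supports, and the image $B$ of $\mathbb B$, lie in $(-\frac14,\frac14)^d$. Then extend periodically. Proposition 2 now applies to $f$.

We work in $\mathcal A=\mathbb T\times[-1,1]^{d-1}$, with coordinates $x=(x_1,x')$. There is an embedding $\Phi:\mathcal A\to\operatorname{int}M$ multiplying $\omega$ by a positive constant.

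* In case S, use symplectic polar coordinates in one plane of a Darboux chart.
* In case V, take any orientation-preserving embedding and make its Jacobian constant by a triangular change of variables. If $M$ has finite volume, the image can be given relative volume greater than $1-\varepsilon$. Indeed, $M$ contains closed balls of almost full volume, and a diffeomorphism carries any small ball onto such a ball.

If $M\subset\mathbb R^d$, we can make $\Phi$ a homothety near $0$. The required correction is a conservative germ fixing $\Phi(0)$, and by the argument above it extends to a conservative diffeomorphism supported near that point.

We also need an auxiliary map $\theta$. In case S let $\theta=\mathrm{id}$. In case V, define $c_0<\frac12$ by $\operatorname{vol}B=(1-\varepsilon)(2c_0)^{d-1}$. We choose $\theta$, the time-one map of periodic potentials, so that
$$\theta(B)\subset(-\tfrac12,\tfrac12)\times(-c_0,c_0)^{d-1}.\tag{4}$$
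To construct it, take a smooth convex body centred at $0$ inside this box, with the same volume as $B$. Interpolate linearly between the $d$-th powers of the two radial functions. This gives domains $B_t$ of constant volume in the open unit cube centred at $0$. The flux form of the velocity of $\partial B_t$ has integral zero, so it is exact on $\partial B_t$. Extend its primitives to potentials supported in the cube. Their flow carries $B$ to $B_t$.

### Step 2. A slow flow with prescribed shapes

Set $\sigma=k^{-r-3}$ and $\eta=k^{-b}$, where $b>r+3$ is chosen below. Define $\rho$ by $\rho^d=\eta\sigma^{d-1}$ in case V and by $\rho^2=\eta\sigma$ in case S. Factor $\theta$ and $f\circ\theta^{-1}$ by Proposition 2, with $m$ chosen after $b$.

Place the following disjoint windows along the circle $x_1\in\mathbb T$, in this order:

1. a base window centred at $0$;
2. one window for each factor of $\theta$, in order of application;
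3. a *reservoir* of length $1-\varepsilon$;
4. one window for each factor of $f\circ\theta^{-1}$, in order of application.

All gaps, and all windows except the reservoir, have length comparable to $1/k$.

Define positive functions $D_1,\dots,D_d$ on $\mathbb T$, constant on each window, as follows.

* For a shear of type $I$, put $D_i=\eta$ if $i\in I$ and $D_i=\sigma$ otherwise.
* For the base window and the two remainders $R$, put $D_i=\rho$. Do the same for the reservoir in case S.
* For the reservoir in case V, put $D_2=\dots=D_d=\Lambda:=(1-\varepsilon)/c_0$ and $D_1=\rho^d\Lambda^{1-d}$.

Across each gap, interpolate the vector $(\log D_i)_i$ using a rescaled fixed step function. Then everywhere $D_1\le\sigma$, and $\prod D_i=\rho^d$ in case V, while $D_iD_{i^*}=\rho^2$ in case S. Also $\|\log D_i\|_s\le ck^s\log k$.

Multiply all the $D_i$ by one constant in $[1-\sigma,1]$ so that
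$$N=\int_0^1\frac{dx_1}{D_1(x_1)}$$
is an integer. We absorb this constant into $\sigma,\eta,\rho,\Lambda$.

Let $\gamma'=D_1(\gamma)$ with $\gamma(0)=0$, and put $\lambda_i=D_i'/D_i$. Define a diffeomorphism $x=\Psi(w)$ of $\mathbb R^d$ by
$$x_1=\gamma(w_1),\qquad x_i=D_i(x_1)\,w_i\quad(i\ge2),$$
with one exception in case S:
$$x_{1^*}=D_{1^*}(x_1)\,w_{1^*}-\sum_{2\le i\le d/2}\lambda_i(x_1)\,x_ix_{i^*}.$$
Then $\Psi^*\omega=\rho^{\deg\omega}\omega$. In case V this holds because the Jacobian matrix is triangular. In case S, direct substitution gives $\sum x_{i^*}dx_i=\rho^2\sum w_{i^*}dw_i$. Moreover $\Psi(w+Ne_1)=\Psi(w)+e_1$. Over each window, $\Psi$ is affine with linear part $\operatorname{diag}(D_i)$.

The field $\Psi_*\partial_1$ has the following potential, which is $1$-periodic in $x_1$:
$$D_1\,x_2\bigwedge_{i\ge3}(dx_i-\lambda_ix_i\,dx_1)\quad\text{(V)},\qquad D_1\Big(x_{1^*}+\sum_{2\le i\le d/2}\lambda_ix_ix_{i^*}\Big)\quad\text{(S)}.$$
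Its $C^{r+1}$ norm on $\mathcal A$ is at most $c\sigma(k\log k)^{r+2}$, which tends to $0$.

Multiply this potential by a fixed cutoff in $x'$, supported in $(-1,1)^{d-1}$ and equal to $1$ near $[-1+\varepsilon,1-\varepsilon]^{d-1}$. Let $F_0$ be its time-one map. Then $F_0\to\mathrm{id}$ in $C^r$. Along trajectories where the cutoff equals $1$, we have $F_0\Psi(w)=\Psi(w+e_1)$. In particular, in the inner part of each window, $F_0$ is the translation $\tau$ by $D_1e_1$.

### Step 3. Inserting the factors

Each factor $S$ is generated by periodic potentials. Transport them by the affine expression of $\Psi$ over the window of $S$. We obtain $\tau$-invariant potentials $\hat\alpha_t$ generating $\Psi S\Psi^{-1}$.

For a shear of type $I$, the potential involves only the variables outside $I$, all of which are scaled by $\sigma$. Up to a translation, its coefficients $a(w)$ become $\eta\sigma\,a(x/\sigma)$. For a remainder, the coefficients become $\rho^2a(x/\rho)$, with $a=O(k^{-m})$ by Lemma 1. Since $\rho\ge\eta$, we get respectively
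$$\|\hat\alpha\|_{r+2}\le c\,\eta\,\sigma^{-r-2},\qquad \|\hat\alpha_t\|_{r+2}\le c\,k^{-m}\eta^{-r-2}.$$
Choose $b$, and then $m$, so that both bounds are at most $ck^{-r-4}$.

Multiply $\hat\alpha_t$ by a fixed cutoff in $x'$, supported in $(-\frac12,\frac12)^{d-1}$ and equal to $1$ near $0$. In each of these windows, replace $\tau$ by the map $P$ of Lemma 3. Call the resulting conservative diffeomorphism $F$.

The modifications have disjoint supports and $C^r$ size at most $c/k$. So $F\to\mathrm{id}$ in $C^r$. Each $\tau^{-1}P=\tau^{-1}\Gamma\tau\Gamma^{-1}$ is conservatively isotopic to the identity with support in a box. Hence $F$ is Hamiltonian in case S.

### Step 4. The return map

Follow the lifted orbit of $\Psi(w)$, for $w\in B$. Between insertions, its $i$-th point is $\Psi(W(w)+ie_1)$, where $W$ is the product of the factors already passed.

This follows by induction, provided the cutoffs are never felt. By Proposition 2, the points $W(w)$ stay bounded. So $|x'|\le c\sigma$ along the orbit, except in the reservoir and its two adjacent gaps in case V. There $W=\theta$ and $D_i\le\Lambda$, so (4) gives $|x_i|\le1-\varepsilon$ for $i\ge2$. The cutoffs are therefore not felt.

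The product of all the factors is $f$. Thus
$$F^N\Psi(w)=\Psi(f(w)+Ne_1)=\Psi(f(w))\quad\text{in }\mathcal A .$$
Near $0$, $\Psi$ is the homothety of ratio $\rho$. For $0<i<N$, a point of the orbit lying in the base window is $\Psi(w+ie_1)$ or $\Psi(f(w)+(i-N)e_1)$. Neither belongs to $\Psi(B)$, since $B\cup f(B)\subset(-\frac14,\frac14)^d$. Hence the $N$ images of $\Psi(B)$ are disjoint.

In case V, the reservoir gives $N\rho^d\ge(1-\varepsilon)\Lambda^{d-1}$. The total volume of the images is therefore
$$N\rho^d\operatorname{vol}B\ \ge\ (1-\sigma)^{d-1}(1-\varepsilon)^{d+1}\operatorname{vol}\mathcal A .$$
Transport $F$ to $M$ by $\Phi$ and extend it by the identity. Since $r$ and $\varepsilon$ are arbitrary, Theorem A follows. ∎

## 4. Proof of Theorem B

Write $w=(x,y,z)\in\mathbb T\times\mathbb T\times\mathbb T^{d-2}$. We use two observations, each valid with $y$ in place of $x$.

**Return maps.** Start with the translation by $e_x/n$ on $\mathbb T^d$, where $n$ is real and large. Insert maps in successive windows away from $x=0$. Suppose these maps are $S_1,\dots,S_j$ when written in the coordinates $(nx,y,z)$. Every orbit then meets the slab $\{0\le x<1/n\}$ exactly once per turn, and a turn takes bounded time. In the rescaled coordinates, the first return map is
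$$w\mapsto S_j\circ\dots\circ S_1(w)-ne_x\pmod{\mathbb Z^d}.\tag{5}$$

**Transverse shears.** Let $Y$ be a shear field or a constant field that is independent of $x$ and has no $x$-component. Take $\Gamma=\mathrm{id}+\chi(x)Y$ in the proof of Lemma 3. This inserts $\mathrm{id}+Y$, with no smallness assumption, by the map
$$P=\tau+\big(\chi(x+\tfrac1n)-\chi(x)\big)Y.\tag{6}$$

The main ingredient is the next lemma. It produces a twist that is large, but whose sum along the orbits of a very small transverse translation is exactly prescribed.

**Lemma 4.** *Fix $r$ and $b$. Let $n\ge1$ and $k^{r+3}\le Q\le k^b$. Let $a=(a_x,a_z):\mathbb T\to\mathbb R^{d-1}$ have mean zero, with $a=O(1)$. For large $k$ there is a divergence-free field $Z$ on $\mathbb R^2\times\mathbb T^{d-2}$ with the following properties.*

1. *$Z=\partial_x/n$ outside a compact subset of $\{\frac18<x<\frac38,\ |y|<1\}$. Its $x$-component is positive, and $\|Z\|_r\le ck^{r+1}/n$.*
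2. *Compared with the flow of $\partial_x/n$, crossing this region leaves $y$ unchanged and adds a vector $T(y)$ to $(nx,z)$. The function $T$ is supported in $(-1,1)$ and satisfies*
$$\sum_{i\in\mathbb Z}T(y+i/Q)=a(Qy).$$

*Proof.* We take $\dot x=K_y/n$ and $\dot y=-K_x/n$, where $K_y>0$ and $K(x,y)=y$ outside the region. The level $K=E$ is a graph $y=Y(x,E)$. Put $A(E)=\int_0^1Y(x,E)\,dx$. The flight time from $x=0$ to $x=1$ is $nA'(E)$. So the first component of $T$ is $T_x=-n(A'-1)$.

*A slow rectangle.* Put $\eta=k/Q$. Fix a bump function $\chi(x,y)=\chi_1(x)\chi_2(y)$ with values in $[0,1]$, supported in $(\frac18,\frac38)\times(-\frac12,\frac12)$ and equal to $1$ on a rectangle $J\times[-\frac14,\frac14]$. Fix $\zeta\ge0$ supported in $(\frac12,1)$, with integral $1$. Define $K^0$ by $K^0=y$ for $y\le-1$ and
$$K^0_y=\eta^{\chi(x,y)}+\zeta(y)\int\big(1-\eta^{\chi(x,u)}\big)\,du .$$
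Then $K^0=y$ outside the region. On the rectangle, $K^0=E_0+\eta y$ for a constant $E_0$. Let $Y_0$ and $A_0$ be the corresponding functions.

We have $K^0_y\ge\eta$, and each $y$-derivative of $\log K_y^0$ is bounded by $c\log k$. Since $\partial_E=(K^0_y)^{-1}\partial_y$, induction gives
$$|\partial_E^jY_0|\le c_j(\eta^{-1}\log k)^j\qquad(j\ge1).$$
Consider the $1$-periodic function $P_0(u)=\sum_i(A_0'-1)\big((u+i)/Q\big)$. Its $l$-th Fourier coefficient is
$$Q\int(A_0'(E)-1)\,e^{-2\pi\mathrm i\,lQE}\,dE .$$
This vanishes for $l=0$, because $A_0(E)-E$ has compact support. For $l\ne0$, integrating by parts $j$ times bounds it by $c_jQ^2(\log k/k)^j|l|^{-j}$. Since $Q\le k^b$, we conclude that $P_0=O(1)$.

*Correcting the flight time.* Let $h=O(1)$ be a periodic primitive of $-a_x/n-P_0$. Fix $\varphi$ supported in $[-1,1]$ with $\sum_i\varphi(u+i)=1$. Fix $\beta$ supported in the interior of $J$, with integral $1$. Define $K$ through its level curves by
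$$Y(x,E)=Y_0(x,E)+\beta(x)\,Q^{-1}h(QE)\,\varphi\big(Q(E-E_0)\big).$$
The change takes place inside the rectangle. There, with $E=E_0+\eta u$, the formula reads
$$y=u+\beta(x)\,Q^{-1}h(QE_0+ku)\,\varphi(ku).$$
The last term has $C^{r+2}$ norm at most $c/k$. So $K=E_0+\eta\,u(x,y)$ is well defined, $K_y>0$, and $u$ is bounded in $C^{r+2}$. Furthermore,
$$\sum_iT_x(E+i/Q)=-n\big(P_0(QE)+h'(QE)\big)=a_x(QE).$$

*The $z$-component.* Put $T_z(E)=a_z(QE)\,\varphi(Q(E-E_0))$ and $\dot z=\beta(x)\,T_z(K)\,\dot x$. This component is independent of $z$, is supported over the rectangle, and has $C^r$ norm at most $ck^r/n$. Its integral along a crossing is $T_z(E)$, which has the required periodization. Finally $\|K^0-y\|_{r+1}\le c(\log k)^{r+1}$, which completes the bound on $Z$. ∎

**Proof of Theorem B.** By Moser's theorem, $G$ is isotopic to the identity through volume-preserving maps. Subtracting mean displacements, we write a lift of $G$ as $f+(p_x,p_y,p_z)$, with $f$ as in Proposition 2.

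Fix $r\geq 1$ and put $s=r+2+\nu$. We will choose $b$ large in terms of $r$ and $d$, and then $m$ large in terms of $b$. Take $q\in[k^b,k^b+1)$ with $q\equiv-p_y\pmod 1$.

*The intermediate map.* Assign successive $y$-windows of length $1/(2k)$, away from $y=0$, to the maps
$$S_1,\ \dots,\ S_k,\quad R,\quad \mathrm{id}+(p_x,0,p_z).$$
Call a nontrivial shear that depends only on $y$ a *twist factor*. Starting from the translation by $e_y/q$, insert all the other maps, read in the coordinates $(x,qy,z)$. There are three cases.

* The last translation, and the shears independent of $y$ with no $y$-component, are inserted by (6).
* A shear in the direction $y$ has a potential of size $O(1/q)$ in the original coordinates. It is inserted by Lemma 3.
* The remainder has potentials of $C^{s+2}$ norm at most $cq^{s+2}k^{-m}\le c/q$, by Lemma 1 and the choice of $m$. It is inserted by Lemma 3.

This gives a volume-preserving map $U$ with
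$$\|U-\mathrm{id}\|_s\le ck^{s+3}/q.\tag{7}$$
Write $U=U'+(v_x,v_y,v_z)$ with $U'\in\mathcal G$. Choose $n\in[k^{2r+2},k^{2r+2}+1)$ with $n\equiv-v_x\pmod1$.

For each twist factor, identify the middle half of its window with $[-1,1]$. Apply Lemma 4 with $Q=q/(8k)$, taking for $a$ the appropriate translate of the displacement of that factor. The resulting fields combine into one divergence-free field $Z$ on $\mathbb T^d$, with
$$\|Z\|_r\le ck^{2r+1}/n\longrightarrow0 .$$
Let $\Theta$ be the map that adds to $(x,z)$ the sum of the resulting vectors $T(y)$.

In the window of a twist factor, $U\circ\Theta$ raises $y$ by $1/q$ and adds $T(y)$ to $(x,z)$. By Lemma 4(2), it inserts exactly that factor. In the other windows, $U\circ\Theta=U$. By (5) and the choice of $q$, the rescaled first return map of $U\circ\Theta$ to $\{0\le y<1/q\}$ is $G$.

*The map close to the identity.* Start with the time-one map of $Z$. It is the translation by $e_x/n$ outside $\{0.1<x<0.4\}$. Crossing that region applies $\Theta$ in the coordinates $(nx,y,z)$, and takes bounded time because $\dot x>0$.

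Insert $U'$, read in the same coordinates, in the window $0.5\le x\le0.7$. By (7) and Lemmas 1 and 3, this costs at most $cn^{r+2}k^{s+3}/q$ in $C^r$. This tends to $0$ if $b$ is large. Insert the translation by $(0,v_y,v_z)$ in the window $0.7\le x\le0.9$, using (6).

The resulting volume-preserving map $g$ tends to the identity in $C^r$. As in (5), its rescaled first return map to $\{0\le x<1/n\}$ is
$$U'\circ\Theta+(-n,v_y,v_z)=U\circ\Theta\pmod{\mathbb Z^d}.$$
Taking first returns twice gives $G$. At both stages every orbit returns in bounded time, so the renormalization is total. ∎

## 5. Proof of Theorem C

Embed $\Sigma$ isometrically in $\mathbb R^3$ to define norms of maps. Estimates (1) and (2) remain valid. All Hamiltonians are locally constant on $\partial\Sigma$. We use two classical results.

**Twist theorem** (Moser; see [Pö] for the measure statement). There are $s_0\ge2$ and $\epsilon_0>0$ such that the following holds for every $\theta_0$. An exact symplectic embedding $\mathbb T\times[1,2]\to\mathbb T\times\mathbb R$ that is $\epsilon_0$-close in $C^{s_0}$ to $(\theta,u)\mapsto(\theta+\theta_0\pm u,u)$ has invariant $C^1$ graphs with irrational rotation numbers, filling a set of positive area.

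**Quantitative Sard theorem** [Y]. If $\|K\|_3\le1$ on $\Sigma$, then $K(\{|\nabla K|\le v\})$ has measure at most $cv^{1/3}$.

The theorem follows by iterating the next statement.

**Proposition 5.** *There are integers $A$ and $r\ge2A+2$, and $\delta_0\in(0,1)$, with the following property. Suppose that $f$ preserves area, has no KAM circles, and satisfies*
$$0<\delta:=\|f-\mathrm{id}\|_0\le\delta_0,\qquad\|f-\mathrm{id}\|_r\le\delta^{-A}.\tag{8}$$
*Then some positive iterate of $f$ is the identity, or satisfies (8) with a number $\delta'\le\delta/2$ in place of $\delta$.*

Indeed, if $g\ne\mathrm{id}$ is as in Theorem C and has no KAM circles, it satisfies (8), and its iterates have no KAM circles either. By interpolation, (8) implies $\|f-\mathrm{id}\|_1\le c\sqrt\delta$. So repeated application shows that $g$ is rigid. A rigid map is not topologically mixing, and
$$h_{\rm top}(g)\le h_{\rm top}(g^{n_i})\le2\log\|Dg^{n_i}\|_0\to0 .$$

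**Conventions for the proof.** The letter $C$ denotes exponents that may change from line to line but are *independent of $A$, $r$ and $f$*. We choose $A$ large, then $r$ even and large in terms of $A$, and then $\delta_0$ small. Put
$$L=\delta^{-A/r}.$$
Any multiplicative constant depending only on $A$ and $r$ is at most $L$. Any power of $L$ that occurs with an exponent depending only on $A$ is at most $\delta^{-1/2}$.

### Step 1. Approximation by a flow

We construct an autonomous Hamiltonian $K$, with vector field $X$ and flow $\phi^t$, such that
$$\|K\|_s\le L^{10s+C}\ \ (s\le r+1),\qquad\|f-\phi^\delta\|_{s_0}\le\delta^A.\tag{9}$$

Interpolation gives $\|f-\mathrm{id}\|_s\le\delta L^{2s+1}$ for $s\le r$. The argument of Lemma 1 applies on $\Sigma$. One interpolates along the geodesics of a metric with geodesic boundary, and solves a Neumann problem in Moser's method. Every area-preserving field tangent to $\partial\Sigma$ is Hamiltonian on these three surfaces. Hence $f$ is the time-one map of a Hamiltonian $\delta H_t$, with $\|H_t\|_s\le L^{2s+C}$ for $s\le r/2$.

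Smooth $H_t$ at frequency $L^{10}$, and restore its boundary values using a fixed collar cutoff. The result satisfies
$$\|\tilde H_t\|_s\le L^{10s+C}\ \ (s\le2r),\qquad\|H_t-\tilde H_t\|_{s_0+1}\le L^{-4r+C}\le\delta^{2A}.$$

Now use the Magnus expansion [Ma], that is, finite-order averaging. It gives functions $K_0,\dots,K_A$ such that the time-one maps of $\epsilon\tilde H_t$ and of $\epsilon\sum_{i\le A}\epsilon^iK_i$ have the same Taylor expansion in $\epsilon$ through order $A+1$. Each $K_i$ is a universal combination of time integrals of iterated Poisson brackets of $i+1$ of the functions $\tilde H_t$. By the Leibniz rule, $\|K_i\|_s\le L^{10s+C(i+1)}$.

Put $K=\sum\delta^iK_i$. This satisfies the first bound in (9). The Taylor remainder at $\epsilon=\delta$ is bounded in $C^{s_0}$ by $\delta^{A+2}$ times a power of $L$ whose exponent depends only on $A$. This gives the second bound.

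Since $\|f-\mathrm{id}\|_0=\delta$, we also have $\max|\nabla K|\ge\frac12$. To compare iterates we will use the identity
$$f^j=\phi^{j\delta}\circ e_{j-1}\circ\dots\circ e_0,\qquad e_i=\phi^{-i\delta}\circ(\phi^{-\delta}\circ f)\circ\phi^{i\delta}.\tag{10}$$

### Step 2. The flow has almost no twist

Put $\mu=\delta^{A/C_0}$, where $C_0$ is a large constant independent of $A$ and $r$. We take $A\ge100C_0$, so $\mu\le\delta^{100}$. A closed orbit belongs to a family of closed orbits parametrized by the energy $E$. Let $T(E)$ be their period.

**Claim.** *If $|\nabla K|\ge\mu$ on a closed orbit and its period is at most $1/\mu$, then $|T'|\le\mu$ at this orbit.*

Suppose $|T'|>\mu$. Transport the orbit along $\nabla K/|\nabla K|^2$. On at least one side, the family continues for an energy interval of length $\mu^C$. Otherwise it would reach $\partial\Sigma$ on both sides, and $\Sigma$ would have tiny area.

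On that side take action-angle coordinates $(\theta,I)$, with $I=0$ on the given orbit. They are obtained from arc length and $K$ by quadratures. So the coordinate map and its inverse have $C^{s_0+2}$ norms at most $\mu^{-C}$. The frequency $\Omega(I)=1/T$ satisfies
$$\|\Omega\|_{s_0+2}\le\mu^{-C},\qquad|\Omega'(0)|=|T'|/T^3\ge\mu^4.$$

Let $j=\lfloor\mu^{-C'}\rfloor$, with $C'$ large compared with the preceding exponents. Put $u=\pm j\delta\,\Omega'(0)I$, with the sign that makes $u$ positive on the chosen side. In the coordinates $(\theta,u)$, on $0\le u\le3$, the maps $\phi^{i\delta}$ with $|i|\le j$ have bounded derivatives up to order $s_0+1$. Also $\phi^{j\delta}$ is $\mu$-close in $C^{s_0}$ to a map $(\theta+\theta_0\pm u,u)$.

By (9), (10) and (2), on $1\le u\le2$ the map $f^j$ differs from $\phi^{j\delta}$ in $C^{s_0}$ by at most $\delta^A\mu^{-C}$. This is at most $\mu$ if $C_0$ is large. The map $f^j$ is exact, because it preserves area and each circle separates $\Sigma$. The twist theorem now gives KAM circles, a contradiction.

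### Step 3. The flow is almost a circle action

We prove that there is $T_0\in[L^{-C},L^C]$ with
$$\|\phi^{T_0}-\mathrm{id}\|_0\le\mu L^C,\qquad\|D\phi^t\|_0\le L^C\quad(|t|\le T_0).\tag{11}$$

*A family of orbits.* The range of $K$ has length at least $L^{-C}$. By the coarea formula, the integral over $E$ of the total period of the level $K=E$ is at most the area of $\Sigma$. Combine this with the quantitative Sard theorem. We find a closed orbit $\gamma_0$ of period $T_0\le L^C$, on which $|\nabla K|\ge L^{-C}$, and whose energy is at distance at least $L^{-C}$ from $K(\partial\Sigma)$. Its curvature and speed are at most $L^C$, so $T_0\ge L^{-C}$. Normalize its energy to $0$.

Continue $\gamma_0$ to a maximal family $\gamma_E$, $E_-\le E\le E_+$, of closed orbits on which $|\nabla K|\ge\mu$. Then $\pm E_\pm\ge L^{-C}$. By Step 2 and continuity, throughout the family
$$|T'(E)|\le\mu,\qquad|T(E)-T_0|\le\mu L^C.\tag{12}$$
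Each end orbit either is a boundary circle or contains a point where $|\nabla K|=\mu$.

*Points of small gradient.* Extend $K$ slightly across $\partial\Sigma$. Suppose $z\in\gamma_E$ and $v=|\nabla K(z)|\le L^{-C_1}$, where $C_1$ is a large exponent fixed below. Let $B=DX(z)$ in a chart from a fixed Darboux atlas. This matrix has trace zero. There are two cases.

**(a)** $\det B\ge-T_0^{-2}$. Since $B^2=-(\det B)\,\mathrm{Id}$, we have $\|e^{tB}\|\le L^C$ for $|t|\le2T_0$. Variation of constants shows that $d(t)=\max_{0\le t'\le t}|\phi^{t'}z-z|$ satisfies $d(t)\le L^C(v+d(t)^2)$. If $C_1$ is large, continuity gives $d(2T_0)\le vL^C$.

So $\gamma_E$ bounds an invariant disc of diameter at most $vL^C$. On this disc $|\nabla K|\le vL^C$ and $|DX-B|\le vL^C$. Hence $\|D\phi^t\|\le L^C$ there for $|t|\le2T_0$. We call an orbit containing such a point $z$ *small*.

**(b)** $\det B<-T_0^{-2}$. By the inverse function theorem, within distance $vL^C$ of $z$ there is a saddle $p$ with $\det DX(p)\le-T_0^{-2}/2$.

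Around every saddle satisfying this inequality, the Morse lemma gives a box $|\xi|,|\zeta|\le\ell=L^{-C}$ in which
$$K=K(p)+\xi\zeta,\qquad\text{area}=b(\xi,\zeta)\,d\xi\,d\zeta .$$
The charts and their inverses have $C^2$ norms at most $L^C$. Shrink $\ell$ so that the boxes are disjoint and $\ell\|\nabla b\|_0\le\frac12\min b$. None of these exponents depends on $C_1$. We may therefore fix $C_1$ so that every point of type (b) lies in a half-size box.

*Orbits that are not small stay away from saddles.* Let $\gamma_E$ be an orbit that is not small. We show that $|\nabla K|\ge L^{-C}$ on it. By symmetry assume $E\ge0$.

Consider its crossings of those boxes for which $h=E-K(p)$ satisfies $|h|<\ell^2/2$. There are at most $L^C$ such crossings, and $h\ne0$ for each. On the remaining arcs, $|\nabla K|\ge L^{-C_1}$. The derivative in $E$ of the time spent on those arcs is the time integral of $\operatorname{div}(\nabla K/|\nabla K|^2)$, plus endpoint terms on the sides of the boxes. It is therefore at most $L^C$ in absolute value.

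The time of one crossing is
$$t(h)=\int_{|h|/\ell}^{\ell}b(\pm\xi,\pm|h|/\xi)\,\frac{d\xi}{\xi}.$$
Differentiate with respect to $|h|$. The lower limit contributes $-b/|h|$. The integrand contributes at most $\ell\|\nabla b\|_0/|h|$ in absolute value. Hence
$$L^{-C}\le-h\,t'(h)\le L^C.$$

If $h>0$, then $K(p)<E_-$. Otherwise, as the energy decreases to $K(p)$, the family would follow this branch of the hyperbola into $p$, contradicting $|\nabla K|\ge\mu$. So $h\ge-E_-\ge L^{-C}$ for these crossings. It follows from (12) that
$$\mu\ \ge\ T'(E)\ \ge\ L^{-C}\sum_{h<0}\frac1{|h|}-L^C .$$
Thus $|h|\ge L^{-C}$ for every crossing, and $|\nabla K|\ge L^{-C}$ on all of $\gamma_E$.

Along such an orbit use the frame $(X,\nabla K/|\nabla K|^2)$. In this frame $D\phi^t$ is unipotent, and its off-diagonal entry is the time integral of a function bounded by $L^C$. Therefore $\|D\phi^t\|\le L^C$ on $\gamma_E$ for $|t|\le T_0$.

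*The ends of the family.* An end orbit that is not a boundary circle contains a point with $|\nabla K|=\mu$, so it is small. Since $X\circ\phi^t=D\phi^t\,X$, we have $|\nabla K|\le\mu L^C$ all along it. By (a), it bounds an invariant disc of diameter at most $\mu L^C$, on which $|\nabla K|\le\mu L^C$. This disc cannot contain $\gamma_0$, so it lies on the side opposite to the family.

The union of the family with these end discs is open and closed in $\Sigma$. It is therefore all of $\Sigma$. The derivative bound in (11) has been proved on each part. The first bound in (11) follows from (12) on the family, and from the diameter bound on the discs.

### Step 4. Choosing the iterate

We first show that
$$\|\phi^t\|_s\le L^{Cs}\qquad(1\le s\le r,\ |t|\le T_0).\tag{13}$$
The disc and annulus are flat. On the sphere, extend the flow homogeneously to $\mathbb R^3\setminus\{0\}$. In the variational equation for $D^s\phi^t$, the inhomogeneous terms are $D^aX(D^{b_1}\phi^t,\dots,D^{b_a}\phi^t)$, with $a\ge2$ and $\sum b_i=s$. By (9), (11) and variation of constants, induction gives $\|D^s\phi^t\|_0\le\Lambda^{2s-1}$, provided $\Lambda^{a-1}\ge L^{10a+C}$ for all $a\ge2$. A fixed power $\Lambda$ of $L$ suffices. This proves (13).

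Interpolating between (11) and (13) with $s=2$ gives $\|\phi^{\pm T_0}-\mathrm{id}\|_1\le\mu^{1/2}L^C$. Put $J=\lfloor\mu^{-1/4}\rfloor$. Estimate (2) applies to the first $J$ powers of $\phi^{\pm T_0}$. Since $T_0\ge2\delta$, we obtain with (1), for $|t|\le J\delta$,
$$\|\phi^t\|_1\le L^C,\qquad\|\phi^t\|_s\le JL^{Cs}\quad(2\le s\le r).$$
Recall that $\delta^{-A}=L^r$. For $i<J$, the maps in (10) therefore satisfy
$$\|e_i-\mathrm{id}\|_1\le\delta^AJL^C,\qquad\|e_i\|_r\le JL^{Cr}.$$
In particular $\sum_{i<J}\|e_i-\mathrm{id}\|_1\le\mu^{1/3}$. Apply (2) and (1) to (10). For $1\le j\le J$ we get
$$\|f^j-\phi^{j\delta}\|_0\le\mu^{1/3}L^C,\qquad\|f^j-\mathrm{id}\|_r\le J^2L^{Cr}\le\delta^{-C_2A},\tag{14}$$
with $C_2$ independent of $A$ and $r$.

By Dirichlet's principle, there are $1\le j\le J$ and $0\le i\le J$ with $|j\delta-iT_0|\le T_0/J$. By (11) and (14),
$$\delta':=\|f^j-\mathrm{id}\|_0\le L^C\big(J^{-1}+J\mu+\mu^{1/3}\big)\le\mu^{1/5}=\delta^{A/(5C_0)}\le\delta/2 .$$
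Take $A\ge5C_0C_2$. If $\delta'>0$, then $\|f^j-\mathrm{id}\|_r\le\delta^{-C_2A}\le(\delta')^{-A}$. This proves Proposition 5 and Theorem C. ∎

## 6. Proofs of the corollaries

Katok [Ka] constructed an ergodic area-preserving diffeomorphism of the disc with nonzero Lyapunov exponents, infinitely tangent to the identity along the boundary. His theorem also gives an ergodic area-preserving diffeomorphism of $\mathbb T^2$ with nonzero exponents that is isotopic to the identity.

**Corollary E.** Apply Theorem A(3) to the first of these maps, and Theorem B to the second. Ergodicity and nonvanishing of the exponents pass from a first return map with bounded return time to the tower over it. On the sphere, disc or annulus, an example with $\varepsilon=0$ would be transitive and of positive entropy, contradicting Theorem C. ∎

**Corollary D.** The torus is covered by Theorem B. On the annulus, let $G$ be Katok's map on a small interior disc and the identity elsewhere. It is compactly isotopic to the identity. Suppose it is a total renormalization of a map $g$ as in Theorem C.

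Almost every $G$-orbit is a fixed point or is dense in the disc. Hence almost every $g$-orbit is periodic or somewhere dense. So $g$ has no KAM circles. By Abramov's formula, $g$ has positive entropy, so it is not rigid. This contradicts Theorem C. ∎
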